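\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\setenumerate[1]{label={\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
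\DeclareMathOperator{\Hl}{H}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\tW}{\widetilde{W}}

\begin{document}

\title{Regular algebraic spaces without enough vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A regular separated noetherian scheme has the resolution property, so it is the stack of fiber functors of its category of vector bundles. We show that both statements fail for algebraic spaces. In characteristic zero, in positive characteristic and in mixed characteristic we construct an excellent, regular and separated algebraic space containing a proper threefold on which all of its vector bundles are trivial. Thus Totaro's question on the resolution property has a negative answer even in the regular case.

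We also construct such a space whose Brauer group is smaller than its cohomological Brauer group. It carries a gerbe which is a regular separated Deligne--Mumford stack but not a quotient stack.
\end{abstract}

\maketitle

\section*{Introduction}

Tannaka's reconstruction recovers an affine gerbe over a field from its vector bundles. The same procedure can be applied to any quasi-compact stack $\cX$. Following Tonini \cite{Ton20}, one considers the stack
\[
\Fib_{\cX}(A)=\{\text{additive, strong monoidal and right exact functors }\Vect(\cX)\to\Vect(A)\}
\]
and the map
\[
\cP\colon\cX\longrightarrow\Fib_{\cX},\qquad(s\colon\Spec A\to\cX)\longmapsto s^*.
\]
If $\cX$ is a quasi-compact fpqc stack with affine diagonal, the two main theorems of \cite{Ton20} show that $\cP$ is an equivalence exactly when $\cX$ has the \emph{resolution property}. This means that every quasi-coherent sheaf is a quotient of a direct sum of vector bundles. For algebraic stacks it is also equivalent to being the quotient of a quasi-affine scheme by $\GL_n$ (see \cite{Tot04,Gro17}).

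The scope of Tannaka's reconstruction is therefore decided by a question of Totaro \cite{Tot04}: does every noetherian algebraic stack with affine diagonal have the resolution property? The basic positive result is due to Kleiman, Borelli and Illusie (see \cite{Bor67} and \cite[II, 2.2.7.1]{SGA6}). It states that every \emph{regular} separated noetherian \emph{scheme} has the resolution property. In this paper we show that this theorem is false for algebraic spaces.

Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $k$, which is admissible in the sense of \ref{def:admissible}. There are such rings in every characteristic. For instance one can take $\mathbb{C}[t]_{(t)}$, the strict henselization of $\Z_{(p)}$, or $k[t]_{(t)}$ for a separably closed field $k$ of characteristic $p$ with $[k:k^p]=\infty$.

\begin{mainthm}[\ref{thm:main}, \ref{cor:consequences}]\label{thmA}
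There are an excellent $R$-algebra $A$ and a regular integral algebraic space $X$, separated and of finite type over $A$, with the following properties.
\begin{enumerate}
\item The generic fiber $X_K$ is an affine space $\A^N_K$ and the special fiber $X_k$ is a smooth variety.
\item There is a smooth proper threefold $W\subseteq X_k$ such that every vector bundle on $X$ is trivial on $W$.
\end{enumerate}
In particular $X$ does not have the resolution property, and $\cP\colon X\to\Fib_X$ contracts $W$ to a point. If $\Q\subseteq R$, then $X$ is open in a regular algebraic space which is proper and birational over $\Spec A$, and for which the same conclusions hold.
\end{mainthm}

Apart from schemes with an ample family of line bundles, the resolution property is known for separated surfaces \cite{SV04,Gro12} and, under mild hypotheses, for separated algebraic spaces away from codimension three \cite{MS23}. See \cite{AHL26} for a recent account of the problem. The failure of reconstruction in Theorem \ref{thmA} is specific to vector bundles, since $X$ can be recovered from its coherent sheaves \cite{HR19} and from its perfect complexes \cite{Bha16}.

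The space $X$ is a counterexample to several other statements (see \ref{cor:consequences}). Its vector bundles do not generate its derived category, and no $\GL_n$-torsor over it is a scheme. It acquires the resolution property after an \'etale covering of the affine base $\Spec A$. Finally, the morphism $X\to\Spec R$ is regular, but $X$ is not a limit of smooth algebraic spaces.

The proof has two ingredients. The first is a smooth proper threefold $W$ on which a vector bundle is trivial as soon as its class in $K_0(W)\otimes\Q$ is trivial (see \ref{thm:rigid}). It is obtained from a blow-up of $(\PP^1)^3$ by flopping $72$ curves. Non-projective threefolds carrying a big divisor of negative cube were found by Koll\'ar \cite{Kol91} and Oguiso \cite{Ogu94}. We combine this kind of negativity with Bogomolov's inequality to control bundles of arbitrary rank.

The second ingredient is a way to replace the generic fiber of a regular $R$-scheme, when it is smooth and affine, by any of a large class of homogeneous spaces in which it embeds. The special fiber does not change, and the result is an excellent regular algebraic space (see \ref{thm:surgery}). If the new generic fiber has trivial rational $K_0$, then all vector bundles have trivial rational class on the special fiber. The underlying ring is obtained by the intersection method of Heinzer, Rotthaus and Wiegand \cite{HRW98,HRW21}, which goes back to Akizuki, Nagata and Heitmann. The flatness required by that method is provided here by a generic translation, as in Kleiman's transversality theorem \cite{Kle74}.

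A different choice of the generic fiber concerns Grothendieck's question \cite{Gro68} whether the Brauer group $\Br(X)$ is the whole torsion subgroup $\Br'(X)$ of $\Hl^2(X,\Gm)$. Equality holds for schemes with an ample line bundle, by a theorem of Gabber \cite{dJ}. Edidin, Hassett, Kresch and Vistoli \cite{EHKV01} related the question to quotient stacks and gave a counterexample which is neither regular nor separated.

\begin{mainthm}[\ref{thm:brauer}]\label{thmB}
Let $\ell$ be a prime invertible in $R$. There are a regular integral algebraic space $X$, separated and of finite type over an excellent $R$-algebra, and a $\mu_\ell$-gerbe $\cX\to X$ such that $\mu_\ell$ acts trivially on every vector bundle on $\cX$. In particular $\Br(X)\neq\Br'(X)$, the regular separated Deligne--Mumford stack $\cX$ is not a quotient stack, and $\cP\colon\cX\to\Fib_{\cX}$ is not faithful.
\end{mainthm}

Each of our spaces is the union of two smooth varieties, but it is not of finite type over a field or over $\Z$, and we make no claim about regular spaces of that kind. The method cannot produce a smooth example, because the cotangent bundle of a smooth space containing $W$ is not trivial on $W$.

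The paper is organized as follows. Section \ref{sec:prelim} collects the results on Grothendieck groups and semistable sheaves that we use. The threefold $W$ is studied in Section \ref{sec:threefold} and the change of the generic fiber in Section \ref{sec:surgery}; these two sections are independent. Theorem \ref{thmA} is proved in Section \ref{sec:failure} and Theorem \ref{thmB} in Section \ref{sec:brauer}.

\section*{Notation}

Throughout, $R$ is a discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $k$. Its completion is $\hR$, and $\hK=\hR[1/t]$. Subscripts denote base change from $R$, as in $X_K$, $X_k$ or $B_{\hR}=B\otimes_R\hR$.

A vector bundle is a locally free sheaf of finite rank, and it is \emph{trivial} if it is free. For a noetherian scheme $T$, we write $K_0(T)$ and $G_0(T)$ for the Grothendieck groups of vector bundles and of coherent sheaves. A variety is an integral separated scheme of finite type over a field. A morphism is \emph{regular} if it is flat with geometrically regular fibers. A \emph{quotient stack} is a stack $[Z/\GL_n]$ with $Z$ an algebraic space. Cohomology with coefficients in $\mu_\ell$ or $\Gm$ is \'etale cohomology.

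\section{Preliminaries}\label{sec:prelim}

\subsection{The base ring}

\begin{defn}\label{def:admissible}
The ring $R$ is \emph{admissible} if $k$ is separably closed and, for every $n$, there are $g_1,\dots,g_n\in\hK$, algebraically independent over $K$, such that $\hK$ is separable over $K(g_1,\dots,g_n)$.
\end{defn}

\begin{example}
If $K$ has characteristic zero, the second condition just says that $\hK/K$ has infinite transcendence degree. So $k[t]_{(t)}$ is admissible if $k$ is algebraically closed of characteristic zero, and so is the strict henselization of $\Z_{(p)}$.

Let now $R=k[t]_{(t)}$, where $k$ is separably closed of characteristic $p$ and has an infinite $p$-basis $\mathcal{B}$. Choose distinct $b_{ij}\in\mathcal{B}$, for $1\le i\le n$ and $j\ge0$, and set $g_i=\sum_jb_{ij}t^j$. Then the differentials $db$ (for $b\in\mathcal{B}$), $dt$ and $dg_1,\dots,dg_n$ are linearly independent in $\Omega_{\hK/\mathbb{F}_p}$. Indeed, a linear relation involves finitely many $db$. Evaluating it on the coefficientwise derivations $\partial/\partial b_{ij}$ for large $j$ shows that it involves no $dg_i$. Evaluating it on $\partial/\partial b$ and $\partial/\partial t$ then shows that it is zero. By the differential criterion for separability, $\hK$ is separable over $K$ and over $K(g_1,\dots,g_n)$, and the $g_i$ are algebraically independent over $K$. Hence $R$ is admissible.
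\end{example}

\emph{From now on $R$ is assumed to be admissible.}

\subsection{Grothendieck groups}

\begin{thm}\label{thm:regular schemes}
Let $T$ be a regular separated noetherian scheme.
\begin{enumerate}
\item \textup{(\cite[II, 2.2.7.1]{SGA6})} The scheme $T$ has an ample family of line bundles. In particular it has the resolution property and $K_0(T)=G_0(T)$.
\item \textup{(Jouanolou and Thomason, \cite[Proposition 4.4]{Wei89})} There is a torsor over $T$, under a vector bundle, whose total space is affine.
\end{enumerate}
\end{thm}

\begin{defn}
A vector bundle $\cE$ of constant rank $r$ on a noetherian scheme $T$ is \emph{$K_0$-trivial} if $[\cE]=r$ in $K_0(T)\otimes\Q$.
\end{defn}

This property is stable under pullback. It is also stable under specialization, by the following standard argument.

\begin{lem}\label{lem:specialization}
Let $T$ be a noetherian scheme, flat over $R$, such that $T_k$ is regular and separated. Let $\cE$ be a vector bundle of rank $r$ on $T$. If $\cE_{|T_K}$ is $K_0$-trivial, then so is $\cE_{|T_k}$.
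\end{lem}

\begin{proof}
By the snake lemma, $[\cF]\mapsto[\cF/t\cF]-[\ker(t\colon\cF\to\cF)]$ defines a homomorphism $G_0(T)\to G_0(T_k)$. It vanishes on sheaves killed by $t$. By the exact sequence $G_0(T_k)\to G_0(T)\to G_0(T_K)\to0$, it factors through a map $G_0(T_K)\to G_0(T_k)=K_0(T_k)$. Since $T$ is flat over $R$, this map sends $[\cE_{|T_K}]-r$ to $[\cE_{|T_k}]-r$.
\end{proof}

\subsection{Semistable sheaves}

Let $T$ be a smooth projective threefold over an algebraically closed field and let $H$ be an ample divisor on it. Semistability refers to the slope $c_1(\cF)\cdot H^2/\rk\cF$. In positive characteristic, $\Phi$ is the absolute Frobenius, and $\cF$ is \emph{strongly semistable} if $\Phi^{e*}\cF$ is semistable for all $e\geq0$. In characteristic zero we use the same words, with $\Phi$ the identity.

\begin{thm}\label{thm:semistable}
In this situation the following statements hold.
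\begin{enumerate}
\item \textup{(\cite[Theorem 2.7]{Lan04})} For every vector bundle $\cF$ there is $e\ge0$ such that the quotients of the Harder--Narasimhan filtration of $\Phi^{e*}\cF$ are strongly semistable.
\item \textup{(Bogomolov's inequality, \cite[Theorem 3.2]{Lan04})} If $\cF$ is torsion free and strongly semistable, then $2\ch_2(\cF)\cdot H\le c_1(\cF)^2\cdot H/\rk\cF$.
\item \textup{(\cite{BdS13}, see also \cite[Proposition 5.1]{Lan11})} If $T$ is rational, then a strongly semistable vector bundle with numerically trivial $c_1$ and $c_2$ is trivial.
\end{enumerate}
\end{thm}

\section{A threefold with few vector bundles}\label{sec:threefold}

In this section we construct a smooth proper $R$-scheme $\cW$, with special fiber $W$, and prove the following.

\begin{thm}\label{thm:rigid}
Every $K_0$-trivial vector bundle on $W$ is trivial.
\end{thm}

\subsection{The construction}

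Set $P=(\PP^1_R)^3$, with coordinates $x_1,x_2,x_3$.

\begin{lem}\label{lem:points}
There are points $p_1,\dots,p_{24}\in P(k)$, no two of which have the same image under any of the three projections, that lie on three divisors of type $(2,2,2)$ in $P_k$ with finite intersection.
\end{lem}

\begin{proof}
The sheaf $\cO(2,2,2)$ is very ample and $k$ is separably closed. So three general divisors of this type meet transversally in $48$ rational points. The pairs of distinct points with a common coordinate form a family of dimension $5$, and passing through such a pair imposes $6$ independent linear conditions on the triple of divisors. Hence a general triple passes through no such pair. Take any $24$ of the $48$ points.
\end{proof}

After a change of coordinates, no coordinate of any $p_i$ is $\infty$. Lift the $p_i$ to points of $\A^3(R)\subseteq P(R)$. Let $\lambda_{ia}\subseteq P$ be the line through $p_i$ along which only $x_a$ varies, and put
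\[
\Lambda_i=\lambda_{i1}\cup\lambda_{i2}\cup\lambda_{i3},\qquad U=P\setminus\bigcup_i\Lambda_i.
\]
A point of $\Lambda_i$ has two coordinates in common with $p_i$, so the $\Lambda_i$ are pairwise disjoint. We are going to blow up the $p_i$ and flop the $\lambda_{ia}$. We do so in toric charts, in order to see that the result is a scheme.

Fix $i$ and translate $p_i$ to the origin. Then $P$ is the toric $R$-scheme whose fan consists of the eight octants in $\Z^3$, with rays $\pm e_1,\pm e_2,\pm e_3$. Blowing up $p_i$ adds the ray $e_0=e_1+e_2+e_3$. For $\{a,b,c\}=\{1,2,3\}$, the strict transform of $\lambda_{ia}$ corresponds to the common face of the cones $\langle e_0,e_b,e_c\rangle$ and $\langle-e_a,e_b,e_c\rangle$, and
\begin{equation}\label{eq:relation}
e_b+e_c=e_0+(-e_a).
\end{equation}
For each $a$ replace these two cones by $\langle e_0,-e_a,e_b\rangle$ and $\langle e_0,-e_a,e_c\rangle$. The new fan is complete and unimodular, so it defines a smooth proper $R$-scheme $P_i$. Let $D_i\subseteq P_i$ be the divisor of the ray $e_0$. The cones of the new fan not containing $e_0$ are the cones of the fan of $P$ containing at most one of $e_1,e_2,e_3$. Therefore
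\[
P_i\setminus D_i=P\setminus\Lambda_i.
\]

\begin{defn}
We denote by $\cW$ the scheme obtained by gluing the open subschemes
\[
\cW_i=P_i\setminus\bigcup_{j\ne i}\Lambda_j=U\cup D_i\qquad(i=1,\dots,24)
\]
along $U$, and we set $W=\cW_k$.
\end{defn}

\begin{lem}
The scheme $\cW$ is smooth and proper over $R$, and its fibers are geometrically integral rational threefolds.
\end{lem}

\begin{proof}
Only properness needs an argument. Since $U$ is dense, it suffices to check the valuative criterion for a valuation ring $V$ over $R$ whose generic point maps to $U$. This map extends uniquely to $P$ and to each $P_i$, and any extension to $\cW$ factors through some $\cW_i$. If the center of $V$ on $P$ lies in $U$, all these extensions coincide. Otherwise the center lies in exactly one $\Lambda_i$. For $j\neq i$ the center on $P_j$ is then the same point of $\Lambda_i$, which is not in $\cW_j$. The center on $P_i$ lies in $D_i\subseteq\cW_i$. In both cases there is exactly one extension to $\cW$.
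\end{proof}

\begin{defn}\label{def:line}
We fix a line $C=\PP^1_k\times\{c_2\}\times\{c_3\}$ contained in $U_k\subseteq W$; any general $c_2,c_3\in k$ will do. We also fix a line bundle $\cL$ on the regular scheme $\cW$ which extends $\cO(1,0,0)_{|U}$. It has degree $1$ on $C$.
\end{defn}

\subsection{Proof of Theorem \ref{thm:rigid}}

A vector bundle $\cE$ on $W$ is trivial if and only if $\Hl^0(W,\cE)\otimes_k\cO_W\to\cE$ is an isomorphism. This can be checked after extending $k$, so in this subsection we work over an algebraic closure of $k$.

Let $\tW$ be the smooth projective threefold obtained from $(\PP^1)^3$ by blowing up the points $p_i$ and then the strict transforms of the $72$ lines $\lambda_{ia}$, which are pairwise disjoint. Denote by $E_i$ and $F_{ia}$ the exceptional divisors, and by $h_a$ the pullback of $\cO(1)$ from the $a$-th factor. These classes form a basis of $\Pic\tW$.

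In the toric chart around $\Lambda_i$, the divisor $F_{ia}$ corresponds to the ray \eqref{eq:relation}. Hence there is a morphism $\pi\colon\tW\to W$, which is the blow-up of the curves given by the cones $\langle e_0,-e_a\rangle$. Its exceptional divisors are the $F_{ia}$. The group $\Pic W$ is generated by the $D_i$ and by the closures of the divisors $\{x_a=\infty\}$, which correspond to the rays $-e_a$. By \eqref{eq:relation}, the subgroup $\pi^*\Pic W$ is generated by the classes
\begin{equation}\label{eq:pullbacks}
E_i+F_{i1}+F_{i2}+F_{i3}\qquad\text{and}\qquad h_a+\sum_{i}F_{ia}.
\end{equation}

For $H\in\Pic\tW\otimes\Q$ consider the bilinear form $(D,D')_H=D\cdot D'\cdot H$ on $\Pic\tW\otimes\Q$.

\begin{lem}\label{lem:theta}
There are an ample divisor $H$ on $\tW$ and a class $\Theta\in\Pic\tW\otimes\Q$ such that:
\begin{enumerate}
\item $(\Theta,\pi^*D)_H=0$ for all $D\in\Pic W$;
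\item $(\Theta,F_{ia})_H<0$ for all $i$ and $a$;
\item $(\Theta,\Theta)_H>0$ and $(\Theta,H)_H>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $H_0=2(h_1+h_2+h_3)-\sum_iE_i$. This class comes from the blow-up of the points, and we claim that it is nef there. It is positive on the curves contained in the exceptional divisors. The three divisors of \ref{lem:points} give three effective representatives of $H_0$, and no other curve lies in all of them. This proves the claim.

The class $H_0$ has degree $1$ on the strict transform of $\lambda_{ia}$. Hence
\[
(h_a,h_b)_{H_0}=2\ \text{ for }a\ne b,\qquad(E_i,E_i)_{H_0}=-1,\qquad(F_{ia},F_{ia})_{H_0}=-1,
\]
and all other products of basis elements vanish. In particular $(-,-)_{H_0}$ is non-degenerate, and
\[
(H_0,h_a)_{H_0}=8,\qquad(H_0,E_i)_{H_0}=1,\qquad(H_0,H_0)_{H_0}=24.
\]
Set $\Theta_0=3H_0+\sum_{i,a}F_{ia}$. Its products with the classes \eqref{eq:pullbacks} are $3-3=0$ and $24-24=0$. Moreover
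\[
(\Theta_0,F_{ia})_{H_0}=-1,\qquad(\Theta_0,\Theta_0)_{H_0}=216-72=144,\qquad(\Theta_0,H_0)_{H_0}=72.
\]
So $H_0$ and $\Theta_0$ satisfy the three conditions.

As $H_0$ is nef, there are ample rational classes $H$ arbitrarily close to it. For such $H$ the form $(-,-)_H$ is non-degenerate, and we define $\Theta$ by the equality of linear forms $(\Theta,-)_H=(\Theta_0,-)_{H_0}$. Conditions 1) and 2) hold by definition. Condition 3) holds for $H$ close enough to $H_0$, because $\Theta$ tends to $\Theta_0$. Finally, replace $H$ by an integral multiple.
\end{proof}

We fix $H$ and $\Theta$ as in the lemma and drop the subscript $H$.

\begin{lem}\label{lem:subsheaves}
Let $\cE$ be a vector bundle on $W$ and let $\cF\subseteq\pi^*\cE$ be a subsheaf with torsion free quotient. Then $(c_1(\cF),\Theta)\le0$.
\end{lem}

\begin{proof}
Let $s=\rk\cF$. Since $\cF$ is a subbundle in codimension one, the map $\det\cF\to\pi^*\bigwedge^s\cE$ does not vanish along any divisor. The morphism $\pi$ is an isomorphism over an open subset $W^\circ\subseteq W$ whose complement has codimension two. As $W$ is smooth, the restriction of this map to $W^\circ$ extends to a map $\cM\to\bigwedge^s\cE$, where $\cM$ is a line bundle on $W$. Let $m_{ia}\ge0$ be the order of vanishing of $\pi^*\cM\to\pi^*\bigwedge^s\cE$ along $F_{ia}$. Then
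\[
c_1(\cF)=\pi^*c_1(\cM)+\sum_{i,a}m_{ia}F_{ia},
\]
and the claim follows from \ref{lem:theta}, 1) and 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\cE$ be a $K_0$-trivial vector bundle on $W$. We first show that $\pi^*\cE$ is strongly semistable. For this we may replace $\cE$ by $\Phi^{e*}\cE$, which is again $K_0$-trivial. By \ref{thm:semistable}, 1) we can then assume that the Harder--Narasimhan filtration
\[
0=\cF_0\subset\cF_1\subset\dots\subset\cF_s=\pi^*\cE
\]
has strongly semistable quotients $\cG_j=\cF_j/\cF_{j-1}$. Set
\[
r_j=\rk\cG_j,\qquad u_j=\frac{c_1(\cG_j)}{r_j},\qquad\mu_j=\frac{(u_j,H)}{(\Theta,H)},
\]
so that $\mu_1>\dots>\mu_s$. Since $(c_1(\cF_s),\Theta)=0$, summation by parts and \ref{lem:subsheaves} give
\begin{equation}\label{eq:abel}
\sum_{j=1}^sr_j\mu_j(u_j,\Theta)=\sum_{j=1}^{s-1}(\mu_j-\mu_{j+1})(c_1(\cF_j),\Theta)\le0.
\end{equation}
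The class $u_j-\mu_j\Theta$ is orthogonal to $H$, so its square is non-positive by the Hodge index theorem. That is,
\begin{equation}\label{eq:hodge}
(u_j,u_j)\le2\mu_j(u_j,\Theta)-\mu_j^2(\Theta,\Theta).
\end{equation}
Combining \ref{thm:semistable}, 2) with \eqref{eq:hodge} and \eqref{eq:abel}, we obtain
\[
0=2\ch_2(\pi^*\cE)\cdot H=\sum_j2\ch_2(\cG_j)\cdot H\le\sum_jr_j(u_j,u_j)\le-(\Theta,\Theta)\sum_jr_j\mu_j^2.
\]
As $(\Theta,\Theta)>0$, all the $\mu_j$ vanish. Hence $s=1$, as required.

Returning to the original $\cE$, the bundle $\pi^*\cE$ is strongly semistable with numerically trivial Chern classes. It is trivial by \ref{thm:semistable}, 3), and so is $\cE=\pi_*\pi^*\cE$.
\end{proof}

\section{Changing the generic fiber}\label{sec:surgery}

In this section we fix the following data:
\begin{itemize}
\item a domain $B$, flat and of finite type over $R$, such that $J=\Spec B_K$ is smooth over $K$;
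\item a group scheme $G$ over $K$ which, as a scheme, is open in an affine space;
\item a smooth affine $K$-variety $Q$ with an action of $G$, such that the map $G\times Q\to Q\times Q$, $(g,q)\mapsto(gq,q)$, is smooth;
\item a closed immersion $\iota\colon J\to Q$ over $K$.
\end{itemize}

\begin{defn}
A \emph{model} is a regular integral scheme $Y$ together with a separated morphism of finite type $Y\to\Spec B$ which is an isomorphism over $J$.
\end{defn}

\begin{thm}\label{thm:surgery}
There are an excellent $R$-subalgebra $A\subseteq K[Q]$ with $A_K=K[Q]$, and an \'etale $A$-algebra $A'$ with $A'_k=A_k$, with the following property. To every model $Y$ one can attach a regular integral algebraic space $X$, separated and of finite type over $A$, such that:
\begin{enumerate}
\item the map $X_K\to\Spec A_K=Q$ is an isomorphism;
\item $X'=X\times_AA'$ is a scheme, and there is an $R$-morphism $\rho\colon X'\to Y$ inducing an isomorphism $X_k=X'_k\simeq Y_k$;
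\item there is a $K$-morphism $\gamma\colon X'_K\to G$ such that the projection $X'_K\to Q$ equals $\gamma\cdot(\iota\circ\rho_K)$;
\item if $Y$ is proper over $B$, then $X$ is proper over $A$; an open immersion of models induces an open immersion of the corresponding spaces.
\end{enumerate}
\end{thm}

\subsection{The ring $A$}

Since $R$ is admissible, there is a point $g\in G(\hK)$, lying over the generic point of $G$, such that $\hK$ is separable over the function field of $G$. Let $m\colon G\times J\to Q$ be the map $(h,y)\mapsto h\cdot\iota(y)$, and consider the composition
\[
\psi\colon K[Q]\xrightarrow{\ m^*\ }K[G]\otimes_KB_K\xrightarrow{\ g^*\otimes1\ }\hK\otimes_KB_K=B_{\hK}.
\]
As $B$ is flat over $R$, the ring $B_{\hR}$ is a subring of $B_{\hK}=B_{\hR}[1/t]$.

\begin{lem}\label{lem:psi}
The map $\psi$ is regular, and $\psi(K[Q])+t^nB_{\hR}=B_{\hK}$ for all $n\geq0$.
\end{lem}

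\begin{proof}
The map $m$ is the composition of a base change $G\times J\to Q\times J$ of $G\times Q\to Q\times Q$ with the projection $Q\times J\to Q$. So it is smooth. The map $g^*\colon K[G]\to\hK$ is regular by the choice of $g$, and so is its finite type base change $g^*\otimes1$. Hence $\psi$ is regular.

The $\hK$-linear extension of $\psi$ corresponds to the closed immersion $g\cdot\iota\colon J_{\hK}\to Q_{\hK}$, so it is surjective. Thus any element of $B_{\hK}$ is a finite sum $\sum c_i\psi(f_i)$ with $c_i\in\hK$ and $f_i\in K[Q]$. Replacing the $c_i$ by close enough elements of $K$ changes this sum by an element of $t^nB_{\hR}$.
\end{proof}

We define
\[
A=\{f\in K[Q]\mid\psi(f)\in B_{\hR}\}.
\]
The fact that flatness of $\psi$ makes $A$ noetherian is a variant of the main theorem of \cite{HRW98}. We include a proof.

\begin{prop}\label{prop:A}
We have $A_K=K[Q]$ and $A/t^nA\simeq B/t^nB$ for all $n$. The ring $A$ is excellent, and $\psi\colon A\to B_{\hR}$ is regular.
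\end{prop}

\begin{proof}
The equality $A_K=K[Q]$ holds because $B_{\hK}=B_{\hR}[1/t]$. The map $A/t^nA\to B_{\hR}/t^nB_{\hR}=B/t^nB$ is injective by the definition of $A$, and surjective by \ref{lem:psi}.

Next we show that $B_{\hR}$ is flat over $A$. The element $t$ is a non-zero divisor in both rings, and they agree modulo $t$. So $\Tor^A_i(B_{\hR},M)=0$ for $i>0$ if $tM=0$. By d\'evissage and passage to the limit, the same holds if every element of $M$ is killed by a power of $t$. It also holds if $t$ acts invertibly on $M$, by \ref{lem:psi}. For arbitrary $M$, the kernel and the cokernel of $M\to M[1/t]$ are $t$-power torsion, and the long exact sequences give $\Tor_1^A(B_{\hR},M)=0$.

It follows that $A\to S=K[Q]\times B_{\hR}$ is faithfully flat. The ring $S$ is excellent, because its factors are of finite type over $K$ and over $\hR$. In particular $A$ is noetherian. The map $A\to B_{\hR}$ is an isomorphism modulo $t$, and it is regular after inverting $t$ by \ref{lem:psi}. Hence it is regular, and so is $A\to S$.

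By \cite[Theorem 32.2]{Mat86}, $A$ is a G-ring. Let $A_1$ be an $A$-algebra of finite type. Then $A_1\to A_1\otimes_AS$ is faithfully flat and regular. The preimage of the regular locus of $A_1$ is the regular locus of $A_1\otimes_AS$, which is open. So the regular locus of $A_1$ is open.

It remains to see that $A_{\mathfrak p}$ is universally catenary for each prime $\mathfrak p$. This is clear if $t\notin\mathfrak p$. Otherwise $A_{\mathfrak p}$ has the same completion as a local ring of $B$. That local ring is a universally catenary domain, so the completion is equidimensional. Hence $A_{\mathfrak p}$ is universally catenary (see \cite[Theorems 31.6 and 31.7]{Mat86}).
\end{proof}

The isomorphism $B_k\simeq A_k$ need not lift to a map $B\to A$, but it does so \'etale locally.

\begin{lem}\label{lem:etale}
There are an \'etale $A$-algebra $A'$ with $A'_k=A_k$, a map of $R$-algebras $\phi\colon B\to A'$ and a point $\gamma\in G(A'_K)$ such that:
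\begin{enumerate}
\item $\phi$ is an isomorphism modulo $t^n$ for all $n$;
\item the projection $\Spec A'_K\to Q$ equals $\gamma\cdot(\iota\circ\Spec\phi_K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $K[G]\otimes_KB_K$ as an $A$-algebra through $m^*$, so that $g^*\otimes1$ is a map of $A$-algebras. Choose finitely many generators of the $K$-algebra $K[G]$. After multiplying them by powers of $t$, their values at $g$ lie in $\hR$. Let $A_1\subseteq K[G]\otimes_KB_K$ be the $A$-subalgebra generated by these elements and by $B$. It is of finite type over $A$, it satisfies $A_1[1/t]=K[G]\otimes_KB_K$, and $g^*\otimes1$ maps it to $B_{\hR}$.

By Popescu's theorem \cite[Tag 07GC]{Stacks}, the regular map $A\to B_{\hR}$ is a filtered colimit of smooth maps. So $A_1\to B_{\hR}$ factors through a smooth $A$-algebra $A_2$. By \cite[Tag 07M7]{Stacks}, the map $A_2\to B_{\hR}/tB_{\hR}=A_k$ lifts to a map of $A$-algebras $A_2\to A'$, where $A'$ is \'etale over $A$ and $A'_k=A_k$.

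Let $\phi$ be the restriction of $A_1\to A'$ to $B$. It is an isomorphism modulo $t$. As $B$ and $A'$ are flat over $R$, it is an isomorphism modulo $t^n$ for all $n$. After inverting $t$, the map $A_1\to A'$ becomes a morphism $\Spec A'_K\to G\times J$ over $Q$. Its second component is $\Spec\phi_K$, and we let $\gamma$ be the first.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surgery}}

Given a model $Y$, set
\[
X'=Y\times_{B,\phi}A'
\]
and let $\rho\colon X'\to Y$ be the projection. The scheme $X'$ is separated and of finite type over $A'$, hence noetherian. Since $Y_K=J$, we have $X'_K=\Spec A'_K$, which is \'etale over $Q$ and therefore regular. By \ref{lem:etale}, the map $\rho$ is an isomorphism modulo $t^n$ for all $n$. So $X'$ and $Y$ have the same complete local rings along the special fiber. Hence $X'$ is regular and flat over $R$.

The maps $\Spec A'\to\Spec A$ and $Q=\Spec A_K\to\Spec A$ form an \'etale covering. We put the scheme $X'$ over the first member and the scheme $Q$ over the second. Since $A'_k=A_k$, the scheme $\Spec(A'\otimes_AA')$ is the disjoint union of the diagonal and of a scheme on which $t$ is invertible. Since $X'\to\Spec A'$ is an isomorphism where $t$ is invertible, we get canonical gluing isomorphisms on all double overlaps. The cocycle condition can be checked on the generic fibers, where it is obvious.

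By \'etale descent for algebraic spaces, there is an algebraic space $X$ over $A$ with $X\times_AA'=X'$ and $X_K=Q$. Being regular, flat over $R$, and separated, of finite type or proper over $A$ are all conditions that can be checked on the covering. The same is true for being an open immersion. Moreover $X$ is integral, since it is reduced and $X_K=Q$ is dense. Finally, 3) follows from \ref{lem:etale}, 2). \qed

\begin{cor}\label{cor:K-trivial}
In the situation of \ref{thm:surgery}, assume that $K_0(Q)\otimes\Q=\Q$. Then every vector bundle on $X$ is $K_0$-trivial on $X_k\simeq Y_k$.
\end{cor}

\begin{proof}
A vector bundle on $X$ is $K_0$-trivial on $X_K=Q$, hence on $X'_K$. Apply \ref{lem:specialization} to the scheme $X'$.
\end{proof}

\section{The failure of Tannaka's reconstruction}\label{sec:failure}

We first place the threefold $W$ of Section \ref{sec:threefold} inside a model.

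\begin{lem}\label{lem:model}
There is a torsor $Y\to\cW$ under a vector bundle such that $J=Y_K$ is affine and $Y_k\to W$ has a section. There is also a finitely generated $R$-subalgebra $B\subseteq\Hl^0(Y,\cO_Y)$ with $B_K=K[J]$, and $Y\to\Spec B$ is a model.
\end{lem}

\begin{proof}
By \ref{thm:regular schemes}, 2) there are a vector bundle $\cV$ on $\cW$ and a class $\xi\in\Hl^1(\cW,\cV)$ whose torsor is affine. Let $Y$ be the torsor of $t\xi$. It is trivial over $W$. Multiplication by $t$ is an automorphism of $\cV_K$, so $Y_K$ is isomorphic, as a scheme, to the generic fiber of the torsor of $\xi$. Hence it is affine.

The scheme $Y$ is integral, and it is smooth, separated and of finite type over $R$. Since $\Hl^0(Y,\cO_Y)[1/t]=K[J]$, finitely many global functions on $Y$ generate the $K$-algebra $K[J]$. Let $B$ be the $R$-algebra that they generate.
\end{proof}

For the rest of the paper we fix $Y$, $J$ and $B$ as in the lemma. We also fix a section of $Y_k\to W$, by which we regard $W$ as a closed subscheme of $Y_k$.

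\begin{thm}\label{thm:main}
Choose a closed immersion $\iota\colon J\to Q=\A^N_K$, and let $G=\Ga^N$ act on $Q$ by translations. Let $X\to\Spec A$ be the algebraic space attached to $Y$ by \ref{thm:surgery}. Then $X_K=\A^N_K$, the special fiber $X_k\simeq Y_k$ is a smooth variety, and every vector bundle on $X$ is trivial on $W$.

If $\Q\subseteq R$, then $X$ is open in a regular algebraic space which is proper and birational over $\Spec A$.
\end{thm}

\begin{proof}
We have $K_0(\A^N_K)=\Z$. By \ref{cor:K-trivial}, every vector bundle on $X$ is $K_0$-trivial on $Y_k$, hence on $W$. By \ref{thm:rigid} it is trivial on $W$.

Assume that $\Q\subseteq R$. By Nagata's theorem, $Y$ is a dense open subscheme of an integral scheme $\overline Y$ which is proper over $B$. The open subscheme $Y_K\subseteq\overline Y_K$ is dense and proper over $J$, so $\overline Y_K=J$. By resolution of singularities (see \cite{Tem08}) we can assume that $\overline Y$ is regular, without changing $Y$. Then $\overline Y$ is a model, and we apply \ref{thm:surgery}, 4).
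\end{proof}

The first point of the next statement completes the proof of Theorem \ref{thmA}. Its proof uses only that vector bundles are trivial on $W$, so it also applies to the proper space just constructed.

\begin{cor}\label{cor:consequences}
The space $X$ of \ref{thm:main} has the following properties.
\begin{enumerate}
\item It does not have the resolution property, and the restriction of $\cP\colon X\to\Fib_X$ to $W$ factors through $\Spec k$.
\item There is a non-zero coherent sheaf $\cF$ on $X$ such that $\Ext^i(\cE,\cF)=0$ for all $i$ and all vector bundles $\cE$.
\item No $\GL_n$-torsor over $X$ is a scheme.
\item After an \'etale covering of $\Spec A$, it becomes a scheme with an ample family of line bundles.
\item The morphism $X\to\Spec R$ is regular, but $X$ is not the limit of any diagram of smooth algebraic spaces over $R$. If $R=k[t]_{(t)}$, the same holds with $k$ in place of $R$.
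\end{enumerate}
\end{cor}

\begin{proof}
1) Let $w\in W$ be a closed point and $\cE$ a vector bundle on $X$. A map $\cE\to\cO_X$ that vanishes at $w$ vanishes on all of $W$, because $\cE_{|W}$ is trivial. So the ideal of $w$ is not a quotient of a direct sum of vector bundles. Moreover, the evaluation maps $\Hl^0(W,\cE_{|W})\otimes_k\cO_W\to\cE_{|W}$ are isomorphisms, natural in $\cE$ and compatible with tensor products. Thus $\cE\mapsto\Hl^0(W,\cE_{|W})$ is a $k$-point of $\Fib_X$ through which $\cP_{|W}$ factors.

2) Take $\cF=\cO_C(-1)$, where $C\subseteq W$ is the line of \ref{def:line}.

3) Suppose that a $\GL_n$-torsor $T\to X$ is a scheme. It is regular, separated and noetherian. By the Quillen--Suslin theorem $T_K\simeq\GL_n\times\A^N_K$, and $T_k$ is a principal prime divisor. Hence $\Pic T=0$, and $T$ is quasi-affine by \ref{thm:regular schemes}, 1). But the torsor is trivial over $W$, so $T$ contains a copy of the proper threefold $W$. This is a contradiction.

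4) Use the covering by $\Spec A'$ and $\Spec A_K$, together with \ref{thm:regular schemes}, 1).

5) The morphism $X\to\Spec R$ is flat and its two fibers are smooth, so it is regular. Let $f\colon X\to Z$ be a morphism to a smooth algebraic space over the base, which is $R$ or $k$. The bundle $f^*\Omega_Z$ is trivial on $C$, so the map $(f^*\Omega_Z)_{|C}\to\Omega_{C/k}=\cO_C(-2)$ is zero. Take the zero tangent vector and a non-zero tangent vector to $C$ at a rational point. They are distinct maps $\Spec k[\epsilon]/(\epsilon^2)\to X$ with the same composition with every such $f$. This contradicts the universal property of a limit.
\end{proof}

\section{The Brauer group}\label{sec:brauer}

Fix a prime $\ell$ invertible in $R$. For a line bundle $\cM$, we denote by $\kappa(\cM)$ its class in $\Hl^2(-,\mu_\ell)$ given by the Kummer sequence. We also write $\cL$ for the pullback to $Y$ of the line bundle of \ref{def:line}. We look for a new generic fiber $Q$ with $K_0(Q)\otimes\Q=\Q$, to which the class $\kappa(\cL_{|J})$ nevertheless extends.

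\subsection{A homogeneous space}

\begin{lem}\label{lem:root}
There is a vector bundle $\cV$ on $J$, of some rank $r>0$, such that $\cV^{\otimes\ell}\otimes\cL_{|J}$ is trivial.
\end{lem}

\begin{proof}
Let $d=\dim J$ and $\nu=[\cL_{|J}^{-1}]-1\in K_0(J)$, so that $\nu^{d+1}=0$. Choose an integer $r>d$ such that the numbers $a_j=r\binom{1/\ell}{j}$ are integers for $0\le j\le d$. The class $v=\sum_{j\le d}a_j\nu^j$ satisfies $v^\ell=r^\ell(1+\nu)$, because this identity holds in the truncated polynomial ring $\Z[\nu]/(\nu^{d+1})$.

As $J$ is affine and $v$ has rank $r>d$, Serre's splitting theorem shows that $v$ is the class of a vector bundle $\cV$. Then $\cV^{\otimes\ell}\otimes\cL_{|J}$ is stably free of rank greater than $d$. It is free by Bass's cancellation theorem. See \cite[Chapter IV]{Bas68} for both theorems.
\end{proof}

Set $n=r^\ell$. The homomorphism $\GL_r\to\GL_n$, $h\mapsto h^{\otimes\ell}$, over $K$ has kernel $\mu_\ell$. Let $\Gamma=\GL_r/\mu_\ell\subseteq\GL_n$ be its image, and put
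\[
Q_0=\GL_n/\Gamma.
\]
This variety is smooth, and it is affine because $\Gamma$ is reductive. Let $\alpha_0\in\Hl^2(Q_0,\mu_\ell)$ be the obstruction to lifting the $\Gamma$-torsor $\GL_n\to Q_0$ to a $\GL_r$-torsor. This torsor is equivariant for the left action of $\GL_n$. Hence the pullbacks of $\alpha_0$ along the action and along the projection $\GL_n\times Q_0\to Q_0$ coincide.

\begin{lem}\label{lem:Q0}
We have $K_0(Q_0)\otimes\Q=\Q$, and there is a morphism $\iota_0\colon J\to Q_0$ with $\iota_0^*\alpha_0=\kappa(\cL_{|J})$.
\end{lem}

\begin{proof}
We use the equivariant Chow rings of \cite{EG98}, with rational coefficients. The scheme $\GL_n$ is a $\Gamma$-stable open subset of the space of $n\times n$ matrices. So $\CH^*(Q_0)=\CH^*_\Gamma(\GL_n)$ is a quotient of $\CH^*(\mathrm{B}\Gamma)$. The map $\CH^*(\mathrm{B}\Gamma)\to\CH^*(\mathrm{B}\GL_r)$ is an isomorphism, because both rings are the Weyl group invariants in the symmetric algebra on the rational characters of a maximal torus.

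Let $\chi\in\CH^*(Q_0)$ be the image of the Chern character of the standard representation of $\GL_r$. Its homogeneous components generate $\CH^*(Q_0)$. Now $\chi^\ell$ is the Chern character of the bundle on $Q_0$ associated with the representation $\Gamma\subseteq\GL_n$, and this bundle is trivial. So $\chi^\ell=r^\ell$. As $\chi-r$ is nilpotent, we get $\chi=r$ and $\CH^*(Q_0)=\Q$. The first claim follows, since the Chern character identifies $K_0(Q_0)\otimes\Q$ with $\CH^*(Q_0)$.

The group $\Gamma$ contains the scalar matrices, so there is a homomorphism
\[
\GL_r\times\Gm\longrightarrow\Gamma,\qquad(h,z)\longmapsto z\,h^{\otimes\ell}.
\]
Through it, the pair $(\cV,\cL_{|J})$ of \ref{lem:root} induces a $\Gamma$-torsor $T$ on $J$. The associated vector bundle of rank $n$ is $\cV^{\otimes\ell}\otimes\cL_{|J}$, which is trivial. Hence $T$ is the pullback of $\GL_n\to Q_0$ along a morphism $\iota_0\colon J\to Q_0$. The pullback of the extension $1\to\mu_\ell\to\GL_r\to\Gamma\to1$ to $\GL_r\times\Gm$ is the Kummer extension of the second factor. So the obstruction to lifting $T$ is $\kappa(\cL_{|J})$.
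\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Choose a closed immersion $\iota_1\colon J\to\A^N_K$ and set
\[
Q=Q_0\times\A^N_K,\qquad G=\GL_n\times\Ga^N,\qquad\iota=(\iota_0,\iota_1)\colon J\to Q.
\]
Then $\iota$ is a closed immersion, and $Q$ is a homogeneous space under $G$ with smooth stabilizer $\Gamma$. So these data satisfy the assumptions of Section \ref{sec:surgery}.

\begin{thm}\label{thm:brauer}
Let $X$ be the algebraic space attached by \ref{thm:surgery} to these data and to the model $Y$. There is a class $\alpha\in\Hl^2(X,\mu_\ell)$ such that $\mu_\ell$ acts trivially on every vector bundle on the corresponding gerbe $\cX\to X$. The image of $\alpha$ in $\Br'(X)$ does not belong to $\Br(X)$, the stack $\cX$ is not a quotient stack, and $\cP\colon\cX\to\Fib_{\cX}$ is not faithful.
\end{thm}

\begin{proof}
By \ref{lem:Q0} and homotopy invariance, $K_0(Q)\otimes\Q=\Q$. By \ref{cor:K-trivial} and \ref{thm:rigid}, every vector bundle on $X$ is trivial on $W$, hence on the line $C$.

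Write again $\alpha_0$ for the pullback of $\alpha_0$ to $Q=X_K$. By the invariance of $\alpha_0$, by \ref{thm:surgery}, 3) and by \ref{lem:Q0}, its restriction to $X'_K$ is
\[
\bigl(\gamma\cdot(\iota\circ\rho_K)\bigr)^*\alpha_0=\rho_K^*\iota^*\alpha_0=\kappa(\rho^*\cL)_{|X'_K}.
\]
The map $X'\to X$ is \'etale and is an isomorphism over the complement of $X_K$. So we have the exact Mayer--Vietoris sequence
\[
\Hl^2(X,\mu_\ell)\longrightarrow\Hl^2(X_K,\mu_\ell)\oplus\Hl^2(X',\mu_\ell)\longrightarrow\Hl^2(X'_K,\mu_\ell).
\]
It yields a class $\alpha$ restricting to $\alpha_0$ on $X_K$ and to $\kappa(\rho^*\cL)$ on $X'$. In particular $\cX\times_XC$ is the gerbe of $\ell$-th roots of $\cL_{|C}=\cO_C(1)$. It carries a line bundle $\cN$ of weight one such that $\cN^{\otimes\ell}$ is the pullback of $\cO_C(1)$.

A vector bundle on $\cX$ is the direct sum of its weight components for $\mu_\ell$. Suppose that $\cE$ is a non-zero vector bundle of weight $j$, with $0<j<\ell$. Its rank is constant, because $X$ is connected. Its restriction to $\cX\times_XC$ has the form $\cN^{\otimes j}\otimes\bigoplus_i\cO_C(d_i)$. The bundle $\cE^{\otimes\ell}$ has weight zero, so it comes from a vector bundle on $X$. The restriction of that bundle to $C$ has the direct summand $\cO_C(j+\ell d_1)$. Since $j+\ell d_1\ne0$, it is not trivial, which is a contradiction. Thus $\mu_\ell$ acts trivially on every vector bundle on $\cX$.

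It follows that $\cP$ kills all stabilizers, so it is not faithful. A quotient stack has a vector bundle on which the stabilizers act faithfully, so $\cX$ is not a quotient stack. Finally, an Azumaya algebra representing the image of $\alpha$ would be the endomorphism algebra of a non-zero vector bundle of weight one on $\cX$ (see \cite{dJ,EHKV01}), and there is none.
\end{proof}

\end{document}
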